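# Ribbons and conjugacy stability in all Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cumplido gave an algorithm deciding conjugacy stability of parabolic subgroups in Artin groups that satisfy three conjectures. Two of these conjectures have since been proved. We prove the third, Godelle's ribbon conjecture, for every Artin group of finite rank. Independently, we give an unconditional criterion for conjugacy stability, show that it implies stability for simultaneous conjugacy, and prove that deciding it is PSPACE-complete.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $A$ be its Artin group, with generators $\sigma_s$. Write $g\mapsto\bar g$ for the projection $A\to W$, and $\mathbf w\in A$ for the positive lift of $w\in W$. The standard parabolic subgroups are $A_I$ and $W_I$, for $I\subseteq S$. If $K\subseteq S$ is *spherical*, meaning that $W_K$ is finite, then $w_K$ is the longest element of $W_K$ and $\Delta_K$ is its lift.

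A subgroup $P\le A$ is *conjugacy stable* if elements of $P$ that are conjugate in $A$ are conjugate in $P$. This property is invariant under conjugation, so among parabolic subgroups it suffices to consider the standard ones.

Let $I\subseteq S$ and $t\in S\setminus I$. Suppose that the component $K$ of $t$ in the Coxeter graph of $I\cup\{t\}$ is spherical. Then $r=\Delta_{K\setminus\{t\}}^{-1}\Delta_K$ satisfies $r^{-1}\{\sigma_i:i\in I\}r=\{\sigma_i:i\in I'\}$ for some $I'\subseteq S$. One calls $r$ an *elementary ribbon* from $I$ to $I'$, and $r^{-1}$ an elementary ribbon from $I'$ to $I$. Let $\operatorname{Ribb}(I,I')$ be the set of products of chains of elementary ribbons leading from $I$ to $I'$.

### Previous results

Cumplido [Cu, Theorem A] proved that conjugacy stability of parabolic subgroups is decidable under three hypotheses. This extended the classifications in spherical type [CCC] and large type [CMV]. The hypotheses now stand as follows.

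1. *Standardisability* holds in all Artin groups, by Blufstein and Paris [BP].
2. *Parabolic closures* exist in all Artin groups, by OpenAI's 2026 proof of the parabolic intersection conjecture [O1].
3. The *ribbon property* says that $g^{-1}A_Ig=A_X$ implies $g\in A_I\operatorname{Ribb}(I,X)$. Godelle conjectured that it always holds [G3]. It is known in spherical type [Pa, G1], in FC type [G2], in dimension two [G3], and in types $\tilde A$ and $\tilde C$ (Haettel; see [Cu, §1]). To my knowledge the general case has remained open.

Digne, Godelle and Michel [DGM] also used retractions to reduce conjugacy between elements of standard parabolic subgroups to problems inside those subgroups.

### New results

**Theorem 1 (the ribbon conjecture).** *Let $A$ be any Artin group of finite rank, $I,X\subseteq S$ and $g\in A$. Then*
$$g^{-1}A_Ig\subseteq A_X\iff g\in\operatorname{Ribb}(I,I')\,A_X\ \text{ for some } I'\subseteq X.$$
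*In particular, $g^{-1}A_Ig=A_X$ if and only if $g\in A_I\operatorname{Ribb}(I,X)$.*

Thus every Artin group satisfies all three hypotheses of [Cu, Theorem A]. Theorem 1 also determines the normaliser of every standard parabolic subgroup: $N_A(A_I)=A_I\operatorname{Ribb}(I,I)$.

**Theorem 2.** *For any Artin group $A$ of finite rank and any $X\subseteq S$, the following are equivalent.*

* (a) *$A_X$ is conjugacy stable in $A$.*
* (b) *For every $g\in A$ there is $h\in A_X$ with $gxg^{-1}=hxh^{-1}$ for all $x\in A_X\cap g^{-1}A_Xg$.*
* (c) *Whenever $I\subseteq X$ and $w\in W$ satisfy $wIw^{-1}\subseteq X$, there is $v\in W_X$ with $vsv^{-1}=wsw^{-1}$ for all $s\in I$.*

By (b), stability for single elements implies stability for tuples and for subgroups.

**Theorem 3.** *Given a Coxeter matrix on $S$ and a subset $X$, the problem of deciding whether $A_X$ is conjugacy stable is PSPACE-complete. It remains so when $A$ has FC type, all labels lie in $\{2,3,\infty\}$, and $|S\setminus X|=1$.*

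### Dependencies and credit

Theorem 1 uses the categorical action and the stabiliser theorem of the preprint [O1], both stated in §3.1. Theorems 2 and 3 use neither [O1] nor Theorem 1.

The idea of comparing the top layer of a complex with a harmonic vector, and of simplifying lower layers while keeping an upper bound on the levels, comes from [O1, O2]. The new ingredient is a descent that uses ribbons only. The use of vanishing self-extensions follows [IU, BDL], and Lemma 4(f) is a form of the Harder–Narasimhan inequality in [BKT]. The implication (c)⇒(b) of Theorem 2 uses the retraction method of [DGM]. The reduction in Theorem 3 is inspired by token sliding [HD].

## 2. Three facts about Coxeter groups

**(C1)** *If $s,t\in S$ and $ws=tw$, then $\mathbf w\sigma_s=\sigma_t\mathbf w$.*

If $\ell(ws)>\ell(w)$, both sides lift $ws$. Otherwise, apply that case to $ws$.

**(C2)** (Deodhar [De]; see also [BH].) *Suppose $w^{-1}W_Iw=W_{I'}$. Write $w=uv$, with $u\in W_I$ and $v$ shortest in $W_Iw$. Then $v$ is a length-additive product of elements $w_{K\setminus\{t\}}w_K$ whose lifts form a chain of elementary ribbons from $I$ to $I'$.*

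In particular, $\mathbf w\in A_I\operatorname{Ribb}(I,I')=\operatorname{Ribb}(I,I')A_{I'}$.

**(C3)** *Let $J$ be spherical and $I\subseteq J$. Let $\mu$ be a $W_I$-invariant linear form on the reflection representation $\mathbb R^J$, which has simple roots $e_j$. There is $w\in W_J$ such that $w^{-1}W_Iw$ is standard and $\mu(we_j)\le0$ for all $j\in J$.*

To see this, choose a $W_I$-invariant form $\eta$ with stabiliser exactly $W_I$. Take it so close to $\mu$ that the two have the same sign on every root where $\mu\ne0$. Choose $w$ with $\eta(we_j)\le0$ for all $j$. Then $\mu(we_j)\le0$, and the stabiliser $w^{-1}W_Iw$ of the antidominant form $\eta\circ w$ is standard.

## 3. The categorical action

### 3.1. Quoted results

Fix $X\subseteq S$. Extend the Coxeter matrix to $\hat S=S\sqcup\{f,o\}$ by setting $m_{fs}=2$ for $s\in X$ and giving every other new pair the label $3$. The vertex $o$ will play no role.

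Let $C=(-2\cos(\pi/m_{st}))_{s,t\in\hat S}$. The group $W$ acts on $\mathbb R^{\hat S}$ by $s(v)=v-(Cv)_se_s$. Inequalities between vectors are coordinatewise.

Following Heng and Licata [HL], [O1, §2] constructs a fusion category and a finite-dimensional graded zigzag algebra $Z=Z^0\oplus Z^1\oplus Z^2$ over a field. Let $\Lambda\ni\mathbf 1$ be the finite set of simple objects of the fusion category, with dimensions $\delta_L>0$. The algebra $Z^0$ is spanned by orthogonal idempotents $\varepsilon_\alpha$, for $\alpha=(s,L)\in\hat S\times\Lambda$. We call $s$ the *colour* of $\alpha$ and of $P_\alpha=Z\varepsilon_\alpha$.

Let $\mathcal D$ be the bounded homotopy category of finitely generated graded projective $Z$-modules. The shift $\langle1\rangle$ raises internal degrees, and $[1]$ lowers cochain degrees. Put $n_{\alpha\beta}=\dim\varepsilon_\alpha Z^1\varepsilon_\beta$. We use the following results.

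**(Z1)** The algebra $Z$ has a nondegenerate symmetric trace supported on $Z^2$, and $n_{\alpha\beta}=0$ when $\alpha,\beta$ have the same colour. The symmetric matrix $\tilde C=2\,\mathrm{Id}-(n_{\alpha\beta})$ satisfies $\tilde C\phi=\phi C$, where $(\phi v)_{(s,L)}=\delta_Lv_s$.

**(Z2)** The functors $B_\alpha Y=\operatorname{Cone}(P_\alpha\otimes\varepsilon_\alpha Y\to Y)$ are autoequivalences. If $n_{\alpha\beta}=0$, then $B_\alpha$ and $B_\beta$ commute. If $n_{\alpha\beta}=1$, they satisfy the braid relation and $B_\alpha B_\beta P_\alpha\cong P_\beta\langle1\rangle[1]$. The assignment $\sigma_s\mapsto\prod_LB_{(s,L)}$ defines an action of $A$ on $\mathcal D$.

**(Z3)** If $K\subseteq S$ is spherical, then $\tilde C$ restricted to $K\times\Lambda$ is a simply laced Cartan matrix of finite type. The element $\Delta_K$ acts as the positive lift of the longest element of its Weyl group.

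**(Z4)** For each object $H$ of the fusion category, there is an additive functor $R_H$ on graded projectives that preserves degrees of maps and satisfies
$$R_HP_{(s,L)}=\bigoplus_{L'}P_{(s,L')}^{\oplus[L\otimes H:L']}.$$
Its extension to $\mathcal D$ commutes with the action of $A$. For $H,L'\in\Lambda$, we have $\sum_L\delta_L[H\otimes L:L']=\delta_H\delta_{L'}$.

**(Z5)** An element $g\in A$ satisfies $gP_{(f,L)}\cong P_{(f,L)}$ for all $L$ if and only if $g\in A_X$.

Statements (Z1)–(Z4) are in [O1, §2]. Statement (Z5) is the stabiliser identity $H(S,1)=A_X$ of [O1], stated in its §1.2.

### 3.2. Layers

Every object of $\mathcal D$ has a minimal representative, whose differential has entries in $Z^1\oplus Z^2$. A summand $P_\alpha\langle i\rangle$ in cochain degree $c$ has *level* $i+c$. Write the differential as $\partial_1+\partial_2$, according to the degree of the entries. Then $\partial_1$ preserves levels and $\partial_2$ lowers them by one.

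The minimal complexes with levels $\le0$, respectively $\ge0$, define the usual linear t-structure $(\mathcal D^{\le0},\mathcal D^{\ge0})$. Its cohomology objects $H^kY$ are called *layers*: $(H^kY)[-k]$ is the level-$k$ part of $Y$, with differential $\partial_1$. The heart $\mathcal H$ has finite length, and its simple objects are the $P_\alpha\langle j\rangle[j]$.

The shift $\langle j\rangle[j]$ preserves levels. We suppress it from the notation, except when applying (Z5), and put
$$\operatorname{Hom}^n(Y,Y')=\bigoplus_j\operatorname{Hom}_{\mathcal D}(Y,Y'\langle j\rangle[j+n]).$$
Then $\operatorname{Hom}^n(P_\alpha,P_\beta)=\varepsilon_\alpha Z^n\varepsilon_\beta$, and the trace gives a duality
$$\operatorname{Hom}^n(Y,Y')^*\cong\operatorname{Hom}^{2-n}(Y',Y).$$
Between objects of $\mathcal H$, only the degrees $n=0,1,2$ occur.

Let $[Y]\in\mathbb Z^{\hat S\times\Lambda}$ be the alternating sum of the composition multiplicities of the layers of $Y$. Put $d(Y)=\phi^{\mathsf T}[Y]\in\mathbb R^{\hat S}$, so that $d(P_{(s,L)})=\delta_Le_s$. The Euler form is
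$$\chi(Y,Y')=\sum_n(-1)^n\dim\operatorname{Hom}^n(Y,Y')=[Y]^{\mathsf T}\tilde C[Y'].$$

Let $J\subseteq S$. A *$J$-subobject* in $\mathcal H$ is a subobject whose composition factors all have colours in $J$. An object $Y$ is *$J$-orthogonal* if $\operatorname{Hom}^n(P_\alpha,Y)=0$ for all $n$ and all $\alpha$ of colour in $J$.

**Lemma 4.**

* (a) *We have $d(gY)=\bar g\,d(Y)$ for $g\in A$.*
* (b) *Elements of $A_J$ do not change the summands of colour outside $J$ in a minimal complex, nor their bidegrees.*
* (c) *Positive elements of $A$ map $\mathcal D^{\ge0}$ into itself. Their inverses map $\mathcal D^{\le0}$ into itself.*
* (d) *An object $Y$ is $\{s\}$-orthogonal if and only if $\sigma_sY\cong Y$.*
* (e) *If $K$ is spherical and $Y\in\mathcal D^{\le b}$, then $\Delta_KY\in\mathcal D^{\le b+1}$. If moreover $H^bY$ has no simple quotient of colour in $K$, then $\Delta_KY\in\mathcal D^{\le b}$.*
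* (f) *Let $J$ be spherical, $w\in W_J$, $Y\in\mathcal D^{\le b}$ and $M=H^bY$. Every $J$-subobject $T\subseteq M$ satisfies*
$$w^{-1}d(M/T)\le d\big(H^b(\mathbf w^{-1}Y)\big),$$
*and equality holds for some such $T$.*

*Proof.* Part (a) follows from the cone formula and $\tilde C\phi=\phi C$. For (b), the summands $P_\beta$ of a minimal complex are counted by tensoring with the simple right module at $\beta$. This functor kills $P_\alpha$ for $\alpha\ne\beta$.

(c) The cone formula gives $B_\alpha P_\alpha\cong P_\alpha[-1]$, and $B_\alpha P_\beta\in\mathcal H$ for $\beta\neq\alpha$. This proves the first assertion. The second follows by taking left orthogonals.

(d) Orthogonality gives $\sigma_sY\cong Y$ by the cone formula. Conversely, if $\sigma_sY\cong Y$ and $\alpha$ has colour $s$, then $\operatorname{Hom}^n(P_\alpha,Y)\cong\operatorname{Hom}^{n+1}(P_\alpha,Y)$ for all $n$. These spaces vanish by boundedness.

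(e) Work in the Weyl group of (Z3). We claim that $\mathbf vP_\alpha\in\mathcal H$ whenever $\ell(vs_\alpha)>\ell(v)$, and argue by induction on $\ell(v)$. If $v\neq1$, choose a right descent $s_\beta$ of $v$. Write $v=v'u$, with $v'$ shortest in $v\langle s_\alpha,s_\beta\rangle$. Then either $u=s_\beta$, or $n_{\alpha\beta}=1$ and $u=s_\alpha s_\beta$. By (Z2), $\mathbf uP_\alpha$ lies in $\mathcal H$ and has composition factors among $P_\alpha,P_\beta$. By induction, $\mathbf v'$ sends both of these into $\mathcal H$. The claim follows.

If $vs_\alpha$ is the longest element, the class of $\mathbf vP_\alpha$ is a simple root. Hence $\Delta_KP_\alpha\cong P_{\alpha^*}[-1]$ for a permutation $\alpha\mapsto\alpha^*$ of $K\times\Lambda$.

Now suppose that the top layer of $\Delta_KY$ has level $c>b$. By (b), it has a simple quotient $P_{\alpha^*}$ of colour in $K$. Applying $\Delta_K^{-1}$ gives a nonzero map $Y\to P_\alpha[1-c]$. Thus $c=b+1$, and $P_\alpha$ is a quotient of $H^bY$.

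(f) Since $\Delta_J\mathbf w^{-1}$ is positive, (c) and (e) give
$$\mathcal D^{\le0}\subseteq\mathbf w\mathcal D^{\le0}\subseteq\mathcal D^{\le1}.$$
Truncating $M$ in the middle t-structure therefore gives a subobject $T_w\subseteq M$ in $\mathcal H$ with
$$\mathbf w^{-1}T_w\in\mathcal H[1],\qquad\mathbf w^{-1}(M/T_w)\in\mathcal H.$$
By (b), $T_w$ is a $J$-subobject. By (c),
$$H^b(\mathbf w^{-1}Y)=H^0(\mathbf w^{-1}M)=\mathbf w^{-1}(M/T_w),$$
so equality holds for $T_w$.

For any $T$, the object $\mathbf w^{-1}(M/T)$ has layers only at levels $-1$ and $0$. Its layer $0$ is a quotient of $H^0(\mathbf w^{-1}M)$. Together with (a), this gives the inequality. ∎

For $g\in A$, put $E_L(g)=gP_{(f,L)}$ and $E(g)=\bigoplus_LE_L(g)$. By Lemma 4(b), the only summand of $E_L(g)$ with colour outside $S$ is one copy of $P_{(f,L)}$, in bidegree $(0,0)$.

**Lemma 5.** *Let $E=E(g)$, $N=H^aE$ and $N_L=H^aE_L(g)$.*

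* (a) *We have $\operatorname{Hom}^n(E,E)=0$ for $n<0$. A nonzero element of $\operatorname{Hom}^0(E,E)$ induces a map on $H^0E$ whose image has a composition factor of colour $f$.*
* (b) *We have $\operatorname{Hom}^1(N,H^bE)=0$ for $a<b$.*
* (c) *If some $P_\alpha$ of colour $s$ is a quotient of $N$, then every $P_\alpha$ of colour $s$ is.*
* (d) *The linear form $\lambda_N(v)=d(N_{\mathbf 1})^{\mathsf T}Cv$ satisfies $\lambda_N(d(Y))=\sum_L\delta_L\,\chi(N_L,Y)$ for all $Y$.*

*Proof.* (a) Since $g$ is an autoequivalence, the negative-degree spaces vanish and $\operatorname{Hom}^0(E,E)$ is spanned by the projections onto the $E_L(g)$.

(b) By duality, it suffices to consider a class in $\operatorname{Hom}^1(H^bE,H^aE)$. Take $E$ minimal. The class is represented by a map $\xi$, with entries in $Z^1$, from the level-$b$ part to a shift of the level-$a$ part, commuting with $\partial_1$. Extend $\xi$ by zero.

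Since $Z^3=0$, we have $\xi\partial_2=\partial_2\xi=0$. Thus $\xi$ defines an element of $\operatorname{Hom}^{a-b+1}(E,E)$. It has degree at most $0$ and induces zero on layers, so it is null-homotopic by (a). The part of the homotopy equation with entries in $Z^1$ involves only $\partial_1$. It shows that the original class is zero.

(c) The functor $R_H$ preserves minimal complexes and levels. It is therefore exact on $\mathcal H$, and $R_HN$ is a sum of copies of the $N_L$. Apply it to a surjection $N\to P_{(s,L)}$, with $H=L^*\otimes L'$. This yields a nonzero map $N\to P_{(s,L')}$.

(d) We have $N_L\cong R_LN_{\mathbf 1}$, so (Z4) gives $\sum_L\delta_L[N_L]=\phi\,d(N_{\mathbf 1})$. Now use $\phi^{\mathsf T}\tilde C=C\phi^{\mathsf T}$. ∎

## 4. Proof of Theorem 1

### 4.1. States and their complexity

A *state* is a pair $(I,g)$ with $g^{-1}A_Ig\subseteq A_X$. For such a pair, $A_I$ fixes $E(g)$ up to isomorphism, so $E(g)$ is $I$-orthogonal by Lemma 4(d).

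A *move* replaces $(I,g)$ by $(I',hg)$, where either

* $h=\mathbf w$ and $wW_Iw^{-1}=W_{I'}$, or
* $h=\mathbf w^{-1}$ and $w^{-1}W_Iw=W_{I'}$.

By (C2), we have $h^{-1}\in\operatorname{Ribb}(I,I')A_{I'}$ in both cases, so the result is again a state.

**Proposition 6.** *Every state can be taken by moves to a state $(I',g')$ with $g'\in A_X$.*

This implies Theorem 1. Indeed, $g'\in A_X$ gives $A_{I'}\subseteq A_X$, hence $I'\subseteq X$, and
$$g\in\operatorname{Ribb}(I,I')A_{I'}\,g'\subseteq\operatorname{Ribb}(I,I')A_X.$$
If $g^{-1}A_Ig=A_X$, then $I'=X$. The converse implications are immediate.

To prove the proposition, we attach a complexity to each state. Let $E=E(g)$, and let $b\ge0$ be its highest level. Put $M=H^bE$ and $m=d(M)$.

Let $p$ be the greatest vector satisfying
$$p\le m,\qquad p=m\ \text{ outside }S,\qquad (Cp)_s\le0\ \text{ for all }s\in S.$$
It exists and is nonnegative. Indeed, $m_fe_f$ satisfies these conditions, and they are preserved by coordinatewise suprema because the off-diagonal entries of $C$ are nonpositive. Put
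$$J=\{s\in S:p_s<m_s\}.$$

We have $(Cp)_j=0$ for $j\in J$, since otherwise $p_j$ could be increased. Thus $W_J$ fixes $p$.

The set $J$ is spherical. Otherwise the submatrix $C_J$ is not positive definite, and Perron–Frobenius gives a nonzero $v\ge0$, supported on $J$, with $Cv\le0$. Adding a small multiple of $v$ to $p$ then contradicts maximality. Consequently $C_J$ is invertible and $C_J^{-1}$ has nonnegative entries.

The *complexity* of the state is $(b,\ \sum_sp_s,\ |J|)$, ordered lexicographically. The vector $p$ is determined by $J$ and by its coordinates outside $J$. Those coordinates are nonnegative integer combinations of the $\delta_L$. Hence only finitely many $p$ have coordinate sum below a given bound, and the complexities are well-ordered.

Call a state *minimal* if it has least complexity among the states reachable from it by moves. It suffices to show that every minimal state has $g\in A_X$.

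### 4.2. Minimal states

**Lemma 7.** *Let $(I,g)$ be minimal.*

* (a) *Every element of $I\setminus J$ commutes with every element of $J$.*
* (b) *Suppose a move is given by $h\in A_J$, and $hE\in\mathcal D^{\le b}$. Then the new state is minimal, with the same $b,p,J$. In particular, $d(H^b(hE))-p$ is strictly positive on $J$ and zero elsewhere.*
* (c) *The object $M$ has a $J$-subobject in which every colour of $J$ occurs.*

*Proof.* (a) Let $\alpha$ have colour $i\in I$. The triangle $\tau_{<b}E\to E\to M[-b]$ shows that $\operatorname{Hom}^1(M,P_\alpha)$ embeds in $\operatorname{Hom}^{1-b}(E,P_\alpha)=0$. Thus $\chi(M,P_\alpha)\ge0$. Summing over the $\alpha$ of colour $i$, with weights $\delta_L$, gives $(Cm)_i\ge0$.

If $i\notin J$, then
$$0\ge(Cp)_i=(Cm)_i+\sum_{j\in J}(-C_{ij})(m_j-p_j).$$
All terms on the right are nonnegative, so $C_{ij}=0$ for all $j\in J$.

(b) By minimality, the new highest level is still $b$. Let $m',p',J'$ be the new data. By Lemma 4(b), $p'\le m'=m=p$ outside $J$. On $J$ we have $C(p'-p)\le0$. These two facts give $C_J\big((p'-p)|_J\big)\le0$, and hence $p'\le p$. Minimality forces $p'=p$. Then $J'\subseteq J$, and minimality forces $J'=J$.

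(c) By (a), $\Delta_J^{-1}$ gives a move. Part (b) applies to it by Lemma 4(c). By Lemma 4(f), some $J$-subobject $T$ satisfies
$$m-d(T)-p=w_J\big(d(H^b(\Delta_J^{-1}E))-p\big).$$
The right side is strictly negative on $J$, whereas $m-p$ is strictly positive there. So $d(T)$ is strictly positive on $J$. ∎

The next two lemmas make the layers $J$-orthogonal, one at a time from the bottom.

**Lemma 8.** *Let $(I,g)$ be minimal and $a\le b$. Suppose $H^kE$ is $J$-orthogonal for all $k<a$. Then some move leads to a minimal state with the same $b,p,J$ and the same layers below $a$, whose layer $a$ has no nonzero $J$-subobject.*

*Proof.* A positive element $h\in A_J$ fixes $\tau_{<a}E$ and maps $\tau_{\ge a}E$ into $\mathcal D^{\ge a}$. So $\tau_{<a}(hE)\cong\tau_{<a}E$. For $\alpha$ of colour in $J$, it follows that
$$\operatorname{Hom}^{a-1}(P_\alpha,hE)=0,\qquad\operatorname{Hom}^{a}(P_\alpha,hE)=\operatorname{Hom}^0(P_\alpha,H^a(hE)).\tag{1}$$

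Choose $w\in W_J$ of maximal length such that $wW_Iw^{-1}$ is a standard subgroup $W_{I'}$ and $E'=\mathbf wE$ lies in $\mathcal D^{\le b}$. The identity has both properties, so $w$ exists. Lemma 7(b) applies to this move.

Suppose that $H^aE'$ has a simple subobject $P_\alpha$ of colour $s\in J$. We shall construct a longer $w$.

By (1), $\operatorname{Hom}^a(P_\alpha,E')\ne0$. Since $E'$ is $I'$-orthogonal, $s\notin I'$. Put $K=(I'\cap J)\cup\{s\}$.

We claim that $H^bE'$ has no simple quotient of colour in $K$. For colours in $I'$, this follows from orthogonality. If there were a quotient of colour $s$, then $P_\alpha$ would be a quotient by Lemma 5(c). The composite
$$E'\to P_\alpha[-b]\to E'[a-b]$$
would induce the nonzero map $H^bE'\to P_\alpha\to H^aE'$. It has degree $a-b\le0$ and factors through an object of colour $s$, contradicting Lemma 5(a). This proves the claim. By Lemma 4(e), $\Delta_KE'\in\mathcal D^{\le b}$.

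Write $w=uv$, with $u\in W_{I'\cap J}$ and $v$ shortest in $W_{I'\cap J}\,w$. Then $\mathbf vE\cong\mathbf u^{-1}E'\cong E'$. If $s$ were a left descent of $v$, say $\mathbf v=\sigma_s\mathbf v'$, then (1) would give
$$\operatorname{Hom}^a(P_\alpha,E')\cong\operatorname{Hom}^{a-1}(P_\alpha,\mathbf v'E)=0,$$
which is false.

So $v$ is shortest in $W_Kv$. Consequently $w_Kv$ is longer than $w$, and its lift $\Delta_K\mathbf v$ maps $E$ into $\mathcal D^{\le b}$. It conjugates $W_I$ to $w_KW_{I'}w_K$, which is standard by Lemma 7(a) for the new state. This contradicts the choice of $w$. ∎

**Lemma 9.** *Let $(I,g)$ be minimal and $a<b$. Suppose $N=H^aE$ has no nonzero $J$-subobject. Then $N$ is $J$-orthogonal and $\operatorname{Hom}^0(N,M)=0$.*

*Proof.* Put $\lambda=\lambda_N$. We first note that
$$\lambda(p)\le0.\tag{2}$$
Indeed, $(Cp)_s\le0$ for $s\in S$. If the colour $f$ occurs in $N$, then $a=0<b$, so $p_f=0$ and $(Cp)_f\le0$ as well.

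Let $T\subseteq M$ be a $J$-subobject. Lemma 5(b) gives $\operatorname{Hom}^1(N,M)=0$, and our hypothesis gives $\operatorname{Hom}^2(N,T)\cong\operatorname{Hom}^0(T,N)^*=0$. Hence $\operatorname{Hom}^1(N,M/T)=0$. By Lemma 5(d),
$$\lambda(d(M/T))\ge0,\quad\text{with equality only if }\operatorname{Hom}^0(N,M/T)=0.\tag{3}$$
We show that equality always holds.

For $w\in W_J$, put
$$m_w=d\big(H^b(\mathbf w^{-1}E)\big),\qquad q_w=w\,m_w.$$
By Lemma 4(f), each $q_w$ has the form $d(M/T)$. Thus $q_w-p\in\mathbb R^J$, and (2) and (3) give
$$\lambda(q_w-p)\ge0.\tag{4}$$

Since $A_{I\cap J}$ fixes $E$, the vector $m_w$ depends only on the coset $W_{I\cap J}\,w$. Therefore $q_{uw}-p=u(q_w-p)$ for $u\in W_{I\cap J}$. Let $\mu$ be the average of $\lambda|_{\mathbb R^J}$ over $W_{I\cap J}$. Then $\mu(q_w-p)$ is the average of the nonnegative numbers $\lambda(q_{uw}-p)$.

By (C3) and Lemma 7(a), we can choose $w\in W_J$ such that $\mathbf w^{-1}$ gives a move and $\mu(we_j)\le0$ for all $j\in J$. By Lemmas 4(c) and 7(b), $m_w-p=\sum_{j\in J}c_je_j$ with every $c_j>0$. Hence
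$$0\le\mu(q_w-p)=\sum_{j\in J}c_j\,\mu(we_j),$$
which forces $\mu=0$. It follows that (4) is an equality for every $w\in W_J$.

Now choose $w\in W_J$ with $\lambda(we_j)\ge0$ for all $j\in J$. For any $J$-subobject $T$, the vector $m_w-w^{-1}d(M/T)$ is nonnegative and supported on $J$, by Lemma 4(b) and (f). Therefore
$$\lambda(d(M/T))\le\lambda(q_w)=\lambda(p)\le0.$$
So equality holds in (3) for every $T$. Taking $T=0$ gives $\operatorname{Hom}^0(N,M)=0$.

Finally, let $j\in J$. By Lemma 7(c), there are $J$-subobjects $T\subset T'$ of $M$ with $T'/T$ simple of colour $j$. Comparing the equalities for $T$ and $T'$ gives $\lambda(e_j)=0$. Also, $T'/T$ embeds in $M/T$, so $\operatorname{Hom}^0(N,T'/T)=0$.

By Lemma 5(c), $\operatorname{Hom}^0(N,P_\alpha)=0$ for every $\alpha$ of colour $j$. By hypothesis and duality, $\operatorname{Hom}^2(N,P_\alpha)=0$. Lemma 5(d) and $\lambda(e_j)=0$ now give $\operatorname{Hom}^1(N,P_\alpha)=0$. ∎

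### 4.3. Proof of Proposition 6

Let $(I,g)$ be minimal. Starting below the lowest layer, apply Lemmas 8 and 9 alternately. We reach a minimal state with the same $b,p,J$ whose layers below $b$ are all $J$-orthogonal. Apply Lemma 8 once more, with $a=b$. The resulting top layer has no nonzero $J$-subobject. By Lemma 7(c), $J=\varnothing$.

Return to $(I,g)$, where we now know that $m=p$. Lemma 9 applies to $N=H^{b-1}E$, and by duality it gives $\operatorname{Hom}^2(M,H^{b-1}E)=0$. Thus $\operatorname{Hom}^{b-k+1}(M,H^kE)=0$ for all $k<b$. The connecting map $M[-b]\to(\tau_{<b}E)[1]$ therefore vanishes, and
$$E\cong\tau_{<b}E\oplus M[-b].$$
By Lemma 5(a), every nonzero direct summand of $E$ has nonzero layer $0$. Hence $b=0$ and $E=M$.

Put $m_0=d(E(1))$, a positive multiple of $e_f$. Then $m=\bar g\,m_0$. Both $m_0$ and $m=p$ satisfy $(Cv)_s\le0$ for all $s\in S$. For any such vector $v$ and any reduced word $w=s_1\cdots s_n$,
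$$wv-v=-\sum_k(Cv)_{s_k}\,s_1\cdots s_{k-1}e_{s_k}\ge0.$$
So $m\ge m_0$ and $m_0\ge m$.

Thus $E$ has no summand of colour in $S$, and $gP_{(f,L)}\cong P_{(f,L)}$, with its original bigrading, for all $L$. By (Z5), $g\in A_X$. This proves Proposition 6 and Theorem 1. ∎

## 5. Proof of Theorem 2

The implication (b)⇒(a) is clear.

**(a)⇒(c).** Let $\mathcal T$ be the set of reflections of $W$, on which $W$ acts by conjugation. There is a homomorphism
$$A\to\mathbb Z[\mathcal T]\rtimes W,\qquad\sigma_s\mapsto([s],s).$$
Indeed, on both sides of a braid relation the first coordinate is the sum of the reflections of the corresponding dihedral group.

Given $I$ and $w$ as in (c), choose distinct positive integers $n_s$ for $s\in I$. Put $x=\prod_{s\in I}\sigma_s^{2n_s}$, in any order. Its image is $(\sum_s2n_s[s],1)$.

By (C1), $\mathbf wx\mathbf w^{-1}\in A_X$. By (a), it equals $hxh^{-1}$ for some $h\in A_X$. Hence
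$$\sum_{s\in I}n_s[wsw^{-1}]=\sum_{s\in I}n_s[\bar hs\bar h^{-1}].$$
Since the $n_s$ are distinct, $v=\bar h$ satisfies (c).

**(c)⇒(b).** For $Y\subseteq S$ there is a set-theoretic retraction $\pi_Y:A\to A_Y$ with the following properties [DGM, Proposition 0.1 and §1].

* (R1) If $\bar g\in W_Y$, then $\pi_Y(gg')=\pi_Y(g)\pi_Y(g')$ for all $g'\in A$.
* (R2) If $\bar g$ is shortest in $W_Y\bar g$, then $\pi_Y(g)$ has trivial image in $W$.
* (R3) Suppose $w=\bar g$ is shortest in $W_YwW_Y$, and put $I=Y\cap w^{-1}Yw$. Then $\pi_Y(gx)=\pi_Y(g)\,\theta_w(\pi_I(x))$ for $x\in A_Y$, where $\theta_w:A_I\to A_Y$ sends $\sigma_s$ to $\sigma_{wsw^{-1}}$.

Multiplying $g$ on either side by elements of $A_X$ does not affect (b). So assume that $w=\bar g$ is shortest in $W_XwW_X$. Put $I=X\cap w^{-1}Xw$, $a=\pi_X(g)$ and $a'=\pi_X(g^{-1})$.

Suppose that $x$ and $y=gxg^{-1}$ lie in $A_X$. Apply $\pi_X$ to $yg=gx$ and to $xg^{-1}=g^{-1}y$. By (R1) and (R3),
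$$y=a\,\theta_w(\pi_I(x))\,a^{-1},\qquad x=a'za'^{-1}\ \text{ for some }z\in A_I.$$
By (R1), $\pi_I$ is a homomorphism on the preimage of $W_I$. That preimage contains $a'$ by (R2). Thus
$$\pi_I(x)=\pi_I(a')\,z\,\pi_I(a')^{-1}=cxc^{-1},\qquad\text{where } c=\pi_I(a')a'^{-1}\in A_X.$$

By (c) and (C1), $\theta_w$ is conjugation by $\mathbf v$ for some $v\in W_X$. The element $h=a\mathbf vc\in A_X$ does not depend on $x$ and satisfies $y=hxh^{-1}$. ∎

## 6. Proof of Theorem 3

### 6.1. The algorithm

A *configuration* in $Y\subseteq S$ is a tuple of distinct elements of $Y$. Let $I$ be its set of entries. A *$Y$-step* chooses $t\in Y$, possibly in $I$, whose component $K$ in $I\cup\{t\}$ is spherical, and conjugates the tuple by $w_K$. Steps are reversible. They are computable in polynomial time from the classification of finite Coxeter groups.

Two configurations in $Y$ are conjugate in $W_Y$ if and only if they are joined by $Y$-steps. For the nontrivial direction, write a conjugating element as $uv$, using (C2) in $W_Y$. Each factor $w_{K\setminus\{t\}}w_K$ of $v$ is a product of steps. The element $u\in W_I$ permutes the simple roots of $I$ up to sign, and the sign is constant on each component of $I$. So $u$ is a product of longest elements of spherical components of $I$, and these are also steps.

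Theorem 2 therefore gives the following criterion.

> $A_X$ is conjugacy stable if and only if any two configurations in $X$ that are joined by $S$-steps are joined by $X$-steps.

Configurations have polynomial size, so both reachability questions lie in PSPACE by Savitch's theorem. Running through all pairs of configurations also takes polynomial space.

### 6.2. Hardness

The following problem is PSPACE-complete [GKMP]. Given a 3-CNF formula and satisfying assignments $a_0,a_1$, decide whether they are *connected*, meaning joined by single-variable flips through satisfying assignments. We delete tautological clauses, and repeat literals so that every clause has three.

**Construction.** Form a set $V$ of generators from the following blocks.

* Each variable gives two vertices, its two literals, joined with label $3$.
* Each clause $l_1\vee l_2\vee l_3$ gives a hexagon $c_1,c_{12},c_2,c_{23},c_3,c_{13}$. Consecutive vertices have label $3$, and its other pairs have label $\infty$.

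Give the pair $(c_D,\neg l_i)$ the label $\infty$ whenever $i\in D$. All other pairs from different blocks commute.

Call a configuration in $V$ *full* if it has one entry in each block, listed in a fixed order of the blocks, and its entries commute. A full configuration is a satisfying assignment together with, for each clause, a vertex $c_D$ whose literals are all true. Choose full configurations $F_0,F_1$ over $a_0,a_1$.

Add one last block, a square $x,z_0,y,z_1$ with sides labelled $3$ and diagonals labelled $\infty$. The vertices $x,y$ commute with $V$. The vertex $z_i$ commutes with the entries of $F_i$ and has label $\infty$ with the rest of $V$. Let $S$ be the resulting set, and put $X=S\setminus\{z_0\}$. The construction takes polynomial time.

In a subset with no label $\infty$, every component is a vertex or an edge labelled $3$. So $A$ has FC type. A nontrivial step exchanges the two ends of an edge labelled $3$, and is allowed exactly when all entries outside that edge commute with both ends. In particular, entries stay in their blocks.

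**Claim.** *The configurations $F_0,F_1$ are joined by $V$-steps if and only if $a_0,a_1$ are connected.*

A step preserves fullness and flips at most one variable, which proves one direction. For the other, fix a satisfying assignment. The permitted positions in each hexagon form a connected set: a vertex, a path of three vertices, or the whole hexagon. When one flip joins two satisfying assignments, each clause has a literal that is true in both. Move each clause entry to such a literal, and then flip the variable. This proves the claim.

**Stability implies connectedness.** The steps $(F_0,x)\to(F_0,z_0)\to(F_0,y)$ are allowed in $S$. If $A_X$ is stable, the two ends are joined by $X$-steps. Along the way, the last entry must visit $z_1$, and at that moment the other entries form $F_1$. By the claim, $a_0,a_1$ are connected.

**Connectedness implies stability.** If $a_0,a_1$ are connected, there is a sequence of $X$-steps
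$$(F_0,x)\leadsto(F_1,x)\to(F_1,z_1)\to(F_1,y)\leadsto(F_0,y).$$
So some $v\in W_X$ centralises the entries of $F_0$ and conjugates $x$ to $y$.

Consider any sequence of nontrivial $S$-steps between configurations in $X$. When an entry moves to $z_0$, it comes from $x$ or $y$, and all other entries belong to $F_0$. No edge labelled $3$ has both ends in $F_0$, so the next step moves that entry from $z_0$ to $x$ or $y$. The combined effect of these two steps is that of conjugation by $1$, $v$ or $v^{-1}$.

All remaining steps are $X$-steps. Hence the two ends of the sequence are conjugate in $W_X$, and $A_X$ is conjugacy stable. ∎
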